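# The Poonen–Rains distribution for elliptic curves with full rational 2-torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the distribution of the 2-Selmer group in the family of all elliptic curves over $\mathbb Q$ with full rational 2-torsion, ordered by height. After removing the contribution of the torsion, it is the Poonen–Rains distribution. Such distributions were previously obtained by averaging over twists. Our main tool is a new character sum estimate, which controls Legendre symbols between the prime factors of $A$, $B$ and $A+B$, conditionally on the symbols involving their largest prime factors.

## 1. Introduction

The group $\mathrm{Sel}_2(E)$ of an elliptic curve $E/\mathbb Q$ classifies the locally soluble binary quartic forms with the invariants of $E$. Tsang and Xiao [TX] counted certain families of quartic forms with Galois group contained in $D_4$. As an application, they proposed the study of 2-Selmer groups of curves with rational 2-torsion.

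For curves with one rational point of order two, the Selmer rank has no limiting probability distribution [KLO]. We treat the remaining case of full rational 2-torsion, in which the quartic forms have Galois group contained in $V_4$. These are the curves
$$E_{A,B}:\ y^2=x(x-A)(x+B),\qquad A,B\in\mathbb Z,\quad AB(A+B)\neq0 .$$
The Poonen–Rains distribution [PR] is
$$\alpha_r=\prod_{j\ge0}(1+2^{-j})^{-1}\prod_{j=1}^r\frac{2}{2^j-1}\qquad(r\ge0),$$
so $\alpha_0=0.2097\ldots$, $\alpha_1=0.4194\ldots$ and $\alpha_2=0.2796\ldots$.

**Theorem 1.1.** *Let $\Omega\subset\mathbb R^2$ be a bounded Jordan measurable set of positive area, and let $\mathcal C$ be a coset of $m_0\mathbb Z^2$ in $\mathbb Z^2$. Let $\mathcal F(X)$ be the set of $(A,B)\in X\Omega\cap\mathcal C$ with $AB(A+B)\ne0$. For every $r\geq0$,*
$$\lim_{X\to\infty}\frac{\#\{(A,B)\in\mathcal F(X):\dim_{\mathbb F_2}\mathrm{Sel}_2(E_{A,B})=r+2\}}{\#\mathcal F(X)}=\alpha_r .$$
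*The same limit holds for the coprime pairs in $\mathcal F(X)$, if $\mathcal C$ contains any. It also holds for isomorphism classes of elliptic curves over $\mathbb Q$ with full rational 2-torsion, ordered by naive height.*

**Corollary 1.2.** *In each of these families, at least $20.97\%$ of the curves have rank $0$, at least $41.94\%$ have $2^\infty$-Selmer corank $1$, and at least $62.91\%$ have rank at most $1$.*

If one grants the 2-converse theorem of the preprint [OA], it follows that at least $41.94\%$ have rank $1$, and that rank equals analytic rank for at least $62.91\%$.

Combining Theorem 1.1 with an upper bound of Koymans and Smith [KS] gives the mean. This is the only result below whose proof uses [KS].

**Corollary 1.3.** *In each of these families the average size of $\mathrm{Sel}_2(E)$ is $12$. The limit superior of the average rank is at most $\sum_{j\ge0}(2^j+1)^{-1}<1.265$.*

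### Previous results

The distribution $(\alpha_r)$ was proved in families of quadratic twists by Heath-Brown [HB2], Swinnerton-Dyer [SD], Kane [Ka] and Smith [Sm2].

For families with varying $j$-invariant, the known results mostly concern moments. Over all elliptic curves, $\#\mathrm{Sel}_2$ has first moment $3$ [BS] and second moment at most $15$ [BSS]. First moments are known or bounded in several families with marked points [BH].

For the family $E_{A,B}$, the best previous results were these.

- Yu [Yu] proved that the average size of $\mathrm{Sel}_2$ is bounded.
- Helfgott [He, Appendix C] proved that the root number averages to zero over coprime pairs.
- Koymans and Smith [KS], building on [KPS], found the order of magnitude of every moment, in every geometric family with constant 2-torsion module. Their method discards the largest bad primes, which costs a constant factor. They describe the determination of the distribution as "usually infeasible".

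To our knowledge, Theorem 1.1 is the first determination of the 2-Selmer distribution in a family over $\mathbb Q$, ordered by height, that does not average over twists. Among coprime pairs $(A,B)$, each $j$-invariant occurs at most twelve times. We do not treat curves with only one point of order two, or higher Selmer groups.

### The method

Put $(A_1,A_2,A_3)=(A,B,-A-B)$. The Selmer group is determined by local data and the Legendre symbols between primes dividing *different* $A_i$. The relation $A_1+A_2+A_3=0$ prevents us from varying these primes independently.

Write $A_i=a_ib_i$ with $a_i$ small. The equation $\sum a_ib_i=0$ is the Plücker relation among the four linear factors of a split binary quartic form. Fix one factor and let the other three, $\ell_1,\ell_2,\ell_3$, vary independently. Then $b_i$ depends only on $\ell_i$, and $a_i$ depends only on the other two.

Consequently, every relevant symbol involving a prime factor of some $b_i$ depends on at most two of the three variables. Cauchy–Schwarz removes all such symbols at once, however large the primes are (§2). We deduce that the law of the *entire* array of symbols is invariant under a large group of sign changes (§4). That invariance determines the Selmer distribution (§§5–6).

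The decomposition into boxes follows Smith [Sm1]. The use of maximal isotropic subspaces follows [PR]. The moment calculation in §6, and its combination with parity, are modelled on [HB2].

Throughout, the indices $i$ are taken modulo $3$, and $[d/p]\in\mathbb F_2$ is the Legendre symbol written additively.

## 2. A character sum over the solutions of a linear equation

We use the following standard estimate [HB1, Lemma 4]. If $|\phi_m|,|\psi_n|\le1$, then
$$\sum_{S\le m<2S}\ \sum_{T\le n<2T}\phi_m\psi_n\Big(\frac nm\Big)\ll ST\min(S,T)^{-1/32},\tag{2.1}$$
where $m$ and $n$ run over odd squarefree integers.

**Proposition 2.1.** *Fix $\lambda\ge1$. Let $X\geq3$ and suppose that*
$$3\le S\le U_1\le U_3,\qquad 3\le T\le U_2\le U_3,\qquad 1\le K:=U_1U_2/U_3\le X.$$
*For $i=1,2,3$, let $F_i(a_i,b_{i+1},b_{i+2})$ be a function of three integers with $|F_i|\le1$. Assume that $F_i$ vanishes unless its arguments are pairwise coprime and*
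$$0<|a_i|\le U_i,\qquad X/(\lambda U_j)\le b_j\le X/U_j\quad(j\ne i).$$
*For each $a_1$ occurring in the support of $F_1$, let $s(a_1)\in[S,2S)$ be a prime dividing $a_1$. For each $a_2$ occurring in the support of $F_2$, let $t(a_2)\in[T,2T)$ be a prime dividing $a_2$. Then*
$$\Sigma=\sum_{a_1b_1+a_2b_2+a_3b_3=0}F_1(a_1,b_2,b_3)F_2(a_2,b_3,b_1)F_3(a_3,b_1,b_2)\Big(\frac{t(a_2)}{s(a_1)}\Big)$$
*satisfies $\Sigma\ll_\lambda X^2\mathcal R^{1/2}$, where*
$$\mathcal R=\frac1K+\Big(1+\frac{KS^2}{U_1^2}\Big)\frac{\log X}{\min(S,T)^{1/32}}.$$

*Proof.* Put $\rho=U_1U_2U_3/X^2$ and $Y_i=\rho(X/U_i)^2$. Then
$$Y_1\ge T,\qquad Y_2=U_1^2/K\ge S,\qquad Y_3=K\ge1,\qquad Y_1Y_2Y_3=\rho X^2 .$$

*Step 1: parametrization.* In a nonzero term, the vector $\mathbf b\in\mathbb Z^3$ is primitive. The cross product $\mathbf c\mapsto\mathbf c\times\mathbf b$ is a bijection from $\mathbb Z^3/\mathbb Z\mathbf b$ onto $\{\mathbf a\in\mathbb Z^3:\mathbf a\cdot\mathbf b=0\}$. For surjectivity, choose $\mathbf u\in\mathbb Z^3$ with $\mathbf u\cdot\mathbf b=1$ and note that $(\mathbf u\times\mathbf a)\times\mathbf b=\mathbf a$.

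With $\ell_i=(c_i,b_i)\in\mathbb Z^2$, we have
$$a_i=\det(\ell_{i+1},\ell_{i+2}).$$
Each $\ell_i$ is primitive, since $\gcd(c_i,b_i)$ divides both $b_i$ and $a_{i+1}$.

Changing the representative $\mathbf c$ translates all three fractions $c_i/b_i$ by the same integer. Hence
$$\Sigma=\rho^{-1}\int_0^1\Sigma_\theta\,d\theta,$$
where $\Sigma_\theta$ is the sum over all $(\ell_1,\ell_2,\ell_3)$ with $c_3/b_3\in[\theta,\theta+\rho)$.

In a nonzero term, $|c_i/b_i-c_j/b_j|=|a_k|/(b_ib_j)\le\lambda^2\rho$ whenever $\{i,j,k\}=\{1,2,3\}$. Let $\mathcal L_i$ be the set of primitive $(c,b)$ with $0<b\le X/U_i$ and
$$|c/b-\theta|\le2\lambda^2\rho\quad(i=1,2),\qquad c/b\in[\theta,\theta+\rho)\quad(i=3).$$
Then $\Sigma_\theta$ is a sum over the full product $\mathcal L_1\times\mathcal L_2\times\mathcal L_3$, and the factor $F_i$ does not depend on $\ell_i$.

*Step 2: lattice points.* If $H\subset\mathbb Z^2$ is a sublattice of index $D$, then
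$$\#(\mathcal L_i\cap H)\ll 1+Y_i/D.\tag{2.2}$$
Indeed, $\mathcal L_i$ lies in a triangle of area $O(Y_i)$ with a vertex at the origin, and its points have distinct slopes. Order the points of $\mathcal L_i\cap H$ by slope. Consecutive points form with the origin non-overlapping triangles, each of area at least $D/2$. This proves (2.2). In particular, $\#\mathcal L_i\ll Y_i$.

*Step 3: Cauchy–Schwarz.* Applying Cauchy–Schwarz in $(\ell_1,\ell_2)$ removes $F_3$ and gives
$$|\Sigma_\theta|^2\ll Y_1Y_2\sum_{\ell,\ell'\in\mathcal L_3}|B(\ell,\ell')|,\qquad
B(\ell,\ell')=\sum_{\ell_1\in\mathcal L_1}\sum_{\ell_2\in\mathcal L_2}\phi(\ell_2)\psi(\ell_1)\Big(\frac ts\Big)\Big(\frac{t'}{s'}\Big).$$
Here $\phi$ and $\psi$ depend on $\ell,\ell'$ and are bounded by $1$. The primes
$$s=s(\det(\ell_2,\ell)),\qquad s'=s(\det(\ell_2,\ell'))$$
are functions of $\ell_2$. The primes
$$t=t(\det(\ell,\ell_1)),\qquad t'=t(\det(\ell',\ell_1))$$
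are functions of $\ell_1$.

For the $O(K)$ pairs with $\ell=\ell'$, we use $B\ll Y_1Y_2$. Now let $\ell\ne\ell'$, so that $0<|\det(\ell,\ell')|\le K$.

If $s=s'$, then $s\mid\det(\ell,\ell')$, because $\ell_2$ is primitive. There are $O(\log X)$ such primes. By (2.2), these terms contribute $O(Y_1Y_2S^{-1}\log X)$.

For the remaining terms, fix $s'$, which can be done in $O(S)$ ways. Then $(t'/s')$ is a function of $\ell_1$, and we absorb it into $\psi$. Group the $\ell_2$ according to $s\neq s'$, and the $\ell_1$ according to $t$. Since $\ell$ and $\ell'$ are primitive, the groups lie in lattices of index $ss'$ and $t$ respectively. By (2.2) they have sizes $O(1+Y_2/S^2)$ and $O(Y_1/T)$. So by (2.1) these terms contribute
$$\ll S\Big(1+\frac{Y_2}{S^2}\Big)\frac{Y_1}{T}\cdot\frac{ST}{\min(S,T)^{1/32}}
=\frac{Y_1Y_2\,(1+S^2/Y_2)}{\min(S,T)^{1/32}}.$$
Altogether, $|\Sigma_\theta|^2\ll(Y_1Y_2K)^2\mathcal R=\rho^2X^4\mathcal R$. Integrating over $\theta$ finishes the proof. ∎

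## 3. Typical triples and boxes

### 3.1 Local conditions

A *triple* is an $\mathbf A=(A_1,A_2,A_3)\in\mathbb Z^3$ with nonzero entries and sum zero. Put $(e_1,e_2,e_3)=(-A_2,A_1,0)$, so that $A_i=e_{i+1}-e_{i+2}$. Then $E=E_{A_1,A_2}$ is the curve $y^2=\prod(x-e_i)$.

We recall complete 2-descent [Si, Chapter X]. For a field $k$, let
$$H(k)=\{(d_1,d_2,d_3)\in(k^\times/k^{\times2})^3:d_1d_2d_3=1\}.$$
For each place $p\le\infty$, let $W_p\subset H(\mathbb Q_p)$ be the Kummer image of $E(\mathbb Q_p)/2E(\mathbb Q_p)$. Every coset of $2E(\mathbb Q_p)$ is infinite, so $W_p$ consists of the classes $(x-e_1,x-e_2,x-e_3)$ of the points with $y\ne0$.

The dimension and the codimension of $W_p$ both equal $1$ for $p=\infty$, $3$ for $p=2$, and $2$ otherwise. For odd $p\nmid A_1A_2A_3$, it is the group of unit classes. The Selmer group consists of the $d\in H(\mathbb Q)$ that lie in every $W_p$.

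The group $W_\infty$ depends only on the signs of the $A_i$. For finite $p$, the group $W_p$ is a locally constant function of $\mathbf A$ in the $p$-adic topology, away from $A_1A_2A_3=0$. Indeed, its order is constant, and an $x$ representing a class still represents it after a small change of the $e_i$.

**Lemma 3.1.** *Let $p$ be an odd prime with $p\mid A_i$ and $p^2\nmid A_1A_2A_3$. Then $d\in W_p$ if and only if $\operatorname{ord}_p d_i$ is even and, with $d_i$ represented by a unit,*
$$[d_i/p]=\operatorname{ord}_p(d_{i+1})\,[A_{i+1}/p].$$

*Proof.* Take $i=1$, so that $\operatorname{ord}_p(e_2-e_3)=1$. The two conditions define a subspace of dimension $2$, so it suffices to check them on points with $y\neq0$.

If $x\notin\mathbb Z_p$, the three classes $x-e_j$ agree, so $d=1$. If $x\in\mathbb Z_p$ and $x\not\equiv e_2 \pmod p$, then $(x-e_2)(x-e_3)$ is the square of a unit. So $d_1=1$ and $d_2$ is a unit.

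If $x\equiv e_2\pmod p$, then $x-e_1\equiv A_2\pmod p$. The valuations of $x-e_2$ and $x-e_3$ have minimum $1$ and equal parity, so both are odd. ∎

### 3.2 Typical triples

Fix $\varepsilon\in(0,1)$. Choose a multiple $N$ of $8m_0$ that is divisible by every prime up to $1/\varepsilon$. Call a residue class of triples modulo $N$ *stable* if it determines $\operatorname{ord}_pA_i$ and $W_p$ for all $i$ and all $p\mid N$. By local constancy, after replacing $N$ by a power of itself, all but a proportion $\varepsilon$ of the classes are stable.

We let $X\to\infty$ with $\varepsilon$ and $N$ fixed. Implied constants may depend on them, except in the notation $O(\varepsilon)$.

Put $L=\log\log X$ and $\delta=1/\log X$. A *short interval* is an interval $((1+\delta)^j,(1+\delta)^{j+1}]$ with $j\in\mathbb Z$. Let $w$ and $z$ be the integral powers of $1+\delta$ nearest to
$$\exp\exp(\sqrt L)\qquad\text{and}\qquad\exp\exp(L-\sqrt L).$$
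A prime is *medium* if it lies in $(w,z]$. Note that
$$\exp(O(L^2))=w^{o(1)}.\tag{3.1}$$

For $k\in\{1,2,3\}$, a *$k$-anchor of scale $Z$* consists of three distinct primes $P_i\mid A_i$ with
$$P_k\in(Z^{598},Z^{599}],\qquad P_i\in(Z^{300},Z^{301}]\quad(i\ne k).$$
Put $J=\lfloor\sqrt L/30\rfloor$ and $z_j=z^{600^j}$. Then $z_{3J}=X^{o(1)}$.

Let $\mathcal A(X)$ be the set of triples with all $|A_i|\le X$. Call $\mathbf A\in\mathcal A(X)$ *typical* if it has the following properties.

- **(T1)** Its class modulo $N$ is stable, and $|A_i|\ge\varepsilon X$ for all $i$.
- **(T2)** The primes $p\nmid N$ that divide $A_1A_2A_3$ divide it exactly once, and they lie in distinct short intervals.
- **(T3)** The number of medium prime factors of each $A_i$ is within $L^{2/3}$ of $L$. Each $A_i$ has at most $L^{2/3}$ other prime factors.
- **(T4)** For each $k$ there is a $k$-anchor of some scale $Z_k\in\{z_j:(k-1)J\le j<kJ\}$.
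- **(T5)** For each $i$, if $d\ne1$ is a squarefree divisor of $NA_{i+1}A_{i+2}$, of either sign and with no medium prime factor, then $(d/p)=-1$ for some medium $p\mid A_i$.

**Lemma 3.2.** *All but $O(\varepsilon)X^2+o(X^2)$ triples in $\mathcal A(X)$ are typical.*

*Proof.* Let $\mathbb P$ be the uniform probability on $\mathcal A(X)$. Since the $A_i$ are nonzero,
$$\mathbb P(m\mid A_i,\ m'\mid A_j)\ll1/(mm')\qquad(i\ne j),\tag{3.2}$$
with an absolute constant.

Property (T1) fails with probability $O(\varepsilon)+o(1)$. By (3.2), the probability that $p^2\mid A_1A_2A_3$ for some $p\nmid N$ is $O(\varepsilon)$. The probability that two distinct prime factors share a short interval is
$$\ll\sum_{p\le X}\frac1p\sum_{p<n\le(1+\delta)p}\frac1n\ll\delta L=o(1).$$
The first part of (T3) follows from the Turán–Kubilius inequality. The second follows from Markov's inequality, since the mean is $O(\sqrt L)$.

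*Property (T4).* Fix $k$, and let $\nu_j$ be the number of $k$-anchors of scale $z_j$. For pairwise coprime $m_i=X^{o(1)}$, the probability that $m_i\mid A_i$ for all $i$ is $(m_1m_2m_3)^{-1}+O(X^{-1+o(1)})$. Together with Mertens' theorem, this gives $\mathbb E\nu_j\asymp1$, and $\operatorname{Cov}(\nu_j,\nu_{j'})\ll X^{-1/2}$ for $j\ne j'$.

The number of prime factors of $A_i$ in $(z_j,z_{j+1}]$ has bounded moments of each order, because these primes have bounded reciprocal sum. So $\mathbb E\nu_j^2\ll1$. By Chebyshev's inequality, all $J$ relevant $\nu_j$ vanish with probability $O(1/J)$.

*Property (T5).* Take $i=1$. Let $\mathcal P$ be the set of primes with $L/3<\log\log p\le L/2$. They are medium, and $\sum_{p\in\mathcal P}1/p=L/6+o(1)$. Call a squarefree $d\ne1$ *exceptional* if
$$\sum_{p\in\mathcal P}\frac1p\Big(\frac dp\Big)>\frac L{12}.$$

By the Siegel–Walfisz theorem, no $d$ with $|d|\le(\log X)^{1000}$ is exceptional when $X$ is large. For $D\ge(\log X)^{1000}$, sum the last inequality over the exceptional $d$ with $D\le|d|<2D$. Separate the sign and the power of $2$ in $d$, and apply (2.1) to each dyadic range of $p$. This shows that there are $O(D(\log X)^{-30})$ such $d$.

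Thus $\sum1/|d|\ll(\log X)^{-29}$, where the sum is over exceptional $d$ with $|d|\le NX^2$. By (3.2), $\mathbb P(d\mid NA_2A_3)\ll\tau(d)/|d|$, with $\tau$ the divisor function. Also $\sum_{d\le NX^2}\tau(d)^2/d\ll(\log X)^4$. By Cauchy–Schwarz, the probability that $NA_2A_3$ has an exceptional divisor is $o(1)$.

Now write $A_2=mb$, where $m>0$ is composed of medium primes and $b$ has no medium prime factor. By Turán–Kubilius, with probability $1-o(1)$ some medium prime factor of $A_2$ exceeds $(\max\mathcal P)^2$. So we may assume that $X/|b|>(\max\mathcal P)^2$, and also that (T3) holds.

Fix $b$ and $A_3$. There are $\exp(O(L^{2/3}))$ candidates for $d$ in (T5). For a non-exceptional candidate, the primes $p\in\mathcal P$ with $(d/p)=-1$ have reciprocal sum at least $L/25$. If (T5) fails for $d$, none of these primes divides $mb+A_3$. By the upper bound sieve, this happens for $O(Xe^{-L/25}/|b|)$ integers $m\le X/|b|$.

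Finally, Mertens' theorem gives $\sum_b1/|b|\ll e^{2\sqrt L}$. Summing over $d$, $b$ and $A_3$ bounds the number of failures by $X^2\exp(-L/25+O(L^{2/3}))=o(X^2)$. ∎

### 3.3 Boxes

Let $\mathbf A^0$ be typical. Write
$$A_i^0=g_i\prod_{v\in V_i}p_v^0,$$
where $g_i$ contains the sign and the primes dividing $N$, and $V_1,V_2,V_3$ are disjoint index sets.

The *box* $\mathcal B$ of $\mathbf A^0$ is the set of all triples $\mathbf A$ of the form $A_i=g_i\prod_{v\in V_i}p_v$, where each $p_v$ is a prime in the same short interval and the same class modulo $N$ as $p_v^0$. The equation $A_1+A_2+A_3=0$ is part of this definition. We never need to know the size of a box.

Two boxes are equal or disjoint. Every $\mathbf A\in\mathcal B$ satisfies
$$A_i\equiv A_i^0\pmod N,\qquad A_i=(1+O(\delta L))A_i^0.\tag{3.3}$$
By stability there are $O(1)$ possibilities for the $g_i$. There are $O(L)$ indices $v$, with $O((\log X)^2)$ choices of interval and residue class for each. So the number of boxes is $\exp(O(L^2))$.

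## 4. Equidistribution of the Legendre symbols

Fix a box $\mathcal B$. Let $\mathcal E$ be the edge set of the complete tripartite graph on $V_1,V_2,V_3$. For $\mathbf A\in\mathcal B$, define $\sigma(\mathbf A)\in\mathbb F_2^{\mathcal E}$ by
$$\sigma_{uv}=\sigma_{vu}=[p_u/p_v]\qquad(u\in V_i,\ v\in V_j,\ 1\le i<j\le3).$$
By quadratic reciprocity, $[p_u/p_v]+[p_v/p_u]$ is constant on $\mathcal B$. So is $[c/p_v]$, for any integer $c$ composed of $-1$ and primes dividing $N$.

Let $M_i\subset V_i$ index the medium primes. A *triangle* consists of one vertex from each $V_i$, and its three edges give a vector in $\mathbb F_2^{\mathcal E}$. Let $G\subset\mathbb F_2^{\mathcal E}$ be the span of the triangles with all three vertices medium.

**Theorem 4.1.** *Uniformly for all boxes $\mathcal B$ and all functions $\Phi:\mathbb F_2^{\mathcal E}\to[0,1]$,*
$$\sum_{\mathbf A\in\mathcal B}\Phi(\sigma(\mathbf A))=\sum_{\mathbf A\in\mathcal B}\frac1{\#G}\sum_{\gamma\in G}\Phi(\sigma(\mathbf A)+\gamma)+O(X^2w^{-1/200}).$$

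*Proof.* Expand $\Phi$ in the characters $\chi_\Gamma(\sigma)=(-1)^{\sum_{e\in\Gamma}\sigma_e}$, where $\Gamma\subset\mathcal E$. There are $\exp(O(L^2))$ characters, and their coefficients are bounded by $1$.

Call a triangle *odd* if an odd number of its edges lie in $\Gamma$. Averaging over $G$ removes exactly those $\Gamma$ that have an odd medium triangle. By (3.1), it suffices to prove for each such $\Gamma$ that
$$\Sigma_\Gamma:=\sum_{\mathbf A\in\mathcal B}\chi_\Gamma(\sigma(\mathbf A))\ll X^2w^{-1/100}.\tag{4.1}$$
By the size of a vertex $v$ we mean $p_v^0$. Fix anchors of $\mathbf A^0$ as in (T4).

*Step 1: moving the odd triangle to an anchor.* Let $(v_1,v_2,v_3)$ be an odd medium triangle, and let $R_k\in V_k$ be the largest vertex of the $k$-anchor. The eight triangles in
$$\{v_1,R_1\}\times\{v_2,R_2\}\times\{v_3,R_3\}$$
cover each of their edges twice. So one of the other seven is odd. Let $k$ be the largest index for which it contains $R_k$. Its other two vertices have size in $(w,Z_k]$, because $Z_k\ge z$ and $Z_k\ge Z_j^{600}$ for $j<k$.

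Relabel so that $k=3$. Write $Z$ for the scale of this anchor and $(P_1,P_2,R)$ for its vertices. We now have an odd triangle $(u_1,u_2,R)$ with $u_1,u_2$ of size in $(w,Z]$.

*Step 2: isolating one odd triangle.* Put $C_3=\{R\}$. Choose sets $C_1,C_2$ and vertices $s\in C_1$, $t\in C_2$ by the first of the following rules that applies.

1. If $(P_1,P_2,R)$ is odd, take $C_1=\{P_1\}$, $C_2=\{P_2\}$ and $(s,t)=(P_1,P_2)$.
2. If $(u_1,P_2,R)$ is odd, take $C_1=\{u_1,P_1\}$, $C_2=\{P_2\}$ and $(s,t)=(u_1,P_2)$.
3. If $(P_1,u_2,R)$ is odd, interchange the indices $1$ and $2$ and use rule 2.
4. Otherwise take $C_1=\{u_1,P_1\}$, $C_2=\{u_2,P_2\}$ and $(s,t)=(u_1,u_2)$.

In every case, $(s,t,R)$ is the only odd triangle in $C_1\times C_2\times C_3$.

*Step 3: isolating one edge.* For $v\in V_i$, the integer $-A_{i+1}A_{i+2}$ is a nonzero square modulo $p_v$. So the sum of the $\sigma_e$ over all edges at $v$ is constant on $\mathcal B$.

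We may therefore replace $\Gamma$ by its symmetric difference with the set of edges at $v$. This changes $\Sigma_\Gamma$ at most by a sign, and it preserves the parity of every triangle. Doing this at suitable vertices of $C_1\cup C_2$, we arrange that no edge of $\Gamma$ joins $R$ to $C_1\cup C_2$. By Step 2, $st$ is then the only edge of $\Gamma$ with both ends in $C_1\cup C_2\cup C_3$.

*Step 4: applying Proposition 2.1.* Let $g=\gcd(g_1,g_2,g_3)$. The integers $g_i/g$ are pairwise coprime, since $\sum A_i^0=0$. Put
$$a_i=\operatorname{sgn}(g_i)\prod_{v\in C_i}p_v,\qquad b_i=\frac{|g_i|}g\prod_{v\in V_i\setminus C_i}p_v.$$
The short intervals are distinct. Hence these six integers are pairwise coprime, and each determines the labelled primes $p_v$ that divide it. The box is described by the equation $\sum a_ib_i=0$, together with a separate condition on each of the six variables.

An edge of $\Gamma$ other than $st$ joins a prime of $a_i$ or $b_i$ to a prime of $b_j$, for some $j\ne i$. Its symbol can therefore be absorbed into one of three functions $F_i(a_i,b_{i+1},b_{i+2})$, as can the separate conditions. So $\pm\Sigma_\Gamma$ has the form treated in Proposition 2.1, with symbol $(p_t/p_s)$.

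Apply the proposition with $3X$ in place of $X$ and with
$$\lambda=3g/\varepsilon,\qquad U_i=2\prod_{v\in C_i}p_v^0,\qquad S=p_s^0/\sqrt2,\qquad T=p_t^0/\sqrt2 .$$
The support conditions follow from (T1) and (3.3). We have
$$2Z^{300}\le U_1,U_2\le2Z^{302},\qquad 2Z^{598}\le U_3\le 2Z^{599},\qquad Z\le K\le2Z^6,$$
so the remaining hypotheses hold, and $1/K\le1/w$.

Under rule 1,
$$(1+KS^2/U_1^2)\min(S,T)^{-1/32}\ll Z^{6-300/32}\le 1/w.$$
Under the other rules $S\le Z$, so $KS^2/U_1^2\ll1$, while $\min(S,T)\gg w$. In all cases $\mathcal R\ll w^{-1/32}\log X$, and (4.1) follows. ∎

## 5. The Selmer group on a box

For $\mathbf A\in\mathcal B$, let $\mathcal S$ consist of $\infty$, the primes dividing $N$, and the $p_v$. The Selmer group lies in the subgroup $\mathcal H\subset H(\mathbb Q)$ of classes supported on $\mathcal S$, which has dimension $2\#\mathcal S$. Using exponent vectors, we identify these spaces $\mathcal H$ for all $\mathbf A\in\mathcal B$.

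The local conditions at $\infty$ and at $p\mid N$ are then the same linear conditions throughout $\mathcal B$. This follows from stability and from the fact that each $p_v$ is fixed modulo $N$.

Let $\mathcal H'\subset\mathcal H$ be the subspace on which these conditions hold and $\operatorname{ord}_{p_v}d_i$ is even for all $i$ and all $v\in V_i$. For $d\in\mathcal H'$ and $v\in V_i$, define elements of $\mathbb F_2$ by
$$\xi_v=\operatorname{ord}_{p_v}d_{i+1},\qquad \eta_v=[d_i/p_v]+\xi_v[A_{i+1}/p_v].$$
By Lemma 3.1, $\mathrm{Sel}_2(E)$ is the common kernel of the $\eta_v$ on $\mathcal H'$.

Up to a signed divisor of $N$, the class $d_i$ equals $\prod_{u\notin V_i}p_u^{\xi_u}$. Hence
$$\eta_v=\sum_{u\notin V_i}\sigma_{uv}\xi_u+\xi_v\sum_{u\in V_{i+1}}\sigma_{uv}+\kappa_v(d)\qquad(v\in V_i),\tag{5.1}$$
where the linear form $\kappa_v$ depends only on $\mathcal B$.

Formula (5.1) makes sense for every $\sigma\in\mathbb F_2^{\mathcal E}$. Let $\mathrm{Sel}(\sigma)\subset\mathcal H'$ be the common kernel of the resulting forms. Then $\mathrm{Sel}(\sigma(\mathbf A))=\mathrm{Sel}_2(E)$.

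Adding a triangle $\Delta=(v_1,v_2,v_3)$ to $\sigma$ adds $\xi_{v_1}+\xi_{v_2}+\xi_{v_3}$ to each $\eta_{v_i}$, and leaves every other $\eta_v$ unchanged. To express this, put $M=M_1\cup M_2\cup M_3$ and $n=\#M$. Write $\mathbf 1_\Delta,\mathbf 1_{M_i}\in\mathbb F_2^M$ for indicator vectors, and put
$$\mathcal G=\operatorname{span}\{\mathbf 1_\Delta\mathbf 1_\Delta^{\mathsf T}:\Delta\in M_1\times M_2\times M_3\}.$$
There is a linear surjection $G\to\mathcal G$, $\gamma\mapsto\Theta_\gamma$, such that adding $\gamma$ to $\sigma$ adds $\Theta_\gamma(\xi_v)_{v\in M}$ to $(\eta_v)_{v\in M}$. The $\eta_v$ with $v\notin M$ do not change.

Let $\mathcal T\subset\mathbb F_2^M$ be the orthogonal complement of all the $\mathbf 1_\Delta$. It consists of $0$ and the three vectors $\mathbf 1_{M_i}+\mathbf 1_{M_j}$ with $i\neq j$. On $\mathbb F_2^M\times\mathbb F_2^M$, define the quadratic form
$$q(\xi,\eta)=\sum_{v\in M}(\xi_v\eta_v+\eta_v^2).$$
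Its polar form $\xi\cdot\eta'+\xi'\cdot\eta$ is nondegenerate.

**Proposition 5.1.** *Let $\mathbf A\in\mathcal B$ be typical. There is a subspace $\Lambda\subset\mathbb F_2^M\times\mathbb F_2^M$ such that:*

- *(a) $\dim\Lambda=n$, and $q$ vanishes on $\Lambda$;*
- *(b) $\mathcal T\times0\subset\Lambda$;*
- *(c) $\Lambda_0=\Lambda\cap(0\times\mathbb F_2^M)$ has dimension $O(L^{2/3})$;*
- *(d) $\mathrm{Sel}(\sigma(\mathbf A)+\gamma)\cong\{(\xi,\eta)\in\Lambda:\eta=\Theta_\gamma\xi\}$ for every $\gamma\in G$.*

*Proof.* Take $\sigma=\sigma(\mathbf A)$. Let $\mathcal U\subset\mathcal H'$ be defined by $\eta_v=0$ for all $v\notin M$. Let $\Lambda$ be the image of $\mathcal U$ under $d\mapsto(\xi_v,\eta_v)_{v\in M}$.

If $\xi_v=0$ for all $v\in M$, then $d$ is supported on the $O(L^{2/3})$ non-medium places of $\mathcal S$. This gives (c).

Suppose that also $\eta_v=0$ for all $v\in M$. Then $d_i$ is represented by a squarefree divisor of $NA_{i+1}A_{i+2}$ with no medium prime factor, and it is a square modulo every medium $p\mid A_i$. By (T5), $d_i=1$. So $\mathcal U\to\Lambda$ is an isomorphism, and (d) follows.

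The torsion point $(e_1,0)$ has Selmer class $(-A_2A_3,A_3,-A_2)$, which maps to $(\mathbf 1_{M_2}+\mathbf 1_{M_3},0)$. Together with the other two points of order two, this gives (b).

For (a), take $d\in\mathcal U$ with squarefree representatives $d_i$, and consider the conic
$$A_1d_1x_1^2+A_2d_2x_2^2+A_3d_3x_3^2=0.$$
Since $\sum A_i(x-e_i)=0$ identically, the conic is soluble at every place $p$ with $d\in W_p$. This includes all non-medium places.

Let $v\in M_i$. If $\xi_v=1$, all three coefficients have valuation $1$ at $p_v$, so the conic is soluble there. If $\xi_v=0$, it is soluble exactly when $-A_{i+1}A_{i+2}d_{i+1}d_{i+2}$ is a square modulo $p_v$. This is the condition $\eta_v=0$.

By Hilbert reciprocity, a conic is insoluble at an even number of places. Therefore $\sum_{v\in M}\eta_v(1+\xi_v)=0$. So $q$ vanishes on $\Lambda$, which forces $\dim\Lambda\le n$.

Finally, the local conditions at the places of $\mathcal S$ amount to $2\#\mathcal S=\dim\mathcal H$ linear equations. We omitted $n$ of them in defining $\mathcal U$. Hence $\dim\Lambda=\dim\mathcal U\ge n$. ∎

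## 6. The random matrix problem

**Proposition 6.1.** *Consider a sequence of data $(M_1,M_2,M_3,\Lambda)$ with $n\to\infty$ and $\#M_i=n/3+o(n)$. Suppose that $\Lambda$ satisfies (a) and (b), and that $\dim\Lambda_0=o(n)$. For $\Theta$ uniform in $\mathcal G$, put*
$$\mathcal K_\Theta=\{(\xi,\eta)\in\Lambda:\eta=\Theta\xi\}.$$
*Then $\mathbb P(\dim\mathcal K_\Theta=r+2)\to\alpha_r$ for every $r\ge0$.*

*Proof.* We have $\mathcal T\times0\subset\mathcal K_\Theta$. Put $r_\Theta=\dim\mathcal K_\Theta-2\ge0$.

*Step 1: parity.* The expression $q(\xi,\Theta\xi)$ is linear in $\Theta$. It vanishes for $\Theta=\mathbf 1_\Delta\mathbf 1_\Delta^{\mathsf T}$, because $\Delta$ has three vertices. So the graph of every $\Theta\in\mathcal G$ is a maximal isotropic subspace for $q$.

Fix $\Delta$. The graphs of $\Theta$ and $\Theta'=\Theta+\mathbf 1_\Delta\mathbf 1_\Delta^{\mathsf T}$ meet in a space $Y$ of dimension $n-1$. They give the two isotropic lines of the hyperbolic plane $Y^\perp/Y$.

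Since $\Lambda\cap Y^\perp=(\Lambda+Y)^\perp$ has dimension $\dim(\Lambda\cap Y)+1$, its image in this plane is an isotropic line. It is therefore exactly one of those two lines, and $|r_\Theta-r_{\Theta'}|=1$. Hence
$$\mathbb E(-1)^{r_\Theta}=0.\tag{6.1}$$

*Step 2: moments.* We claim that, for every fixed $k\geq1$,
$$\mathbb E\prod_{j=0}^{k-1}(2^{r_\Theta}-2^j)\longrightarrow2^{k(k+1)/2}.\tag{6.2}$$
The product equals $4^{-k}\mathcal N_k$, where $\mathcal N_k$ counts the $k$-tuples $(\xi^{(a)},\eta^{(a)})_{a\le k}$ in $\mathcal K_\Theta$ with the $\xi^{(a)}$ linearly independent modulo $\mathcal T$.

Write a $k$-tuple in $\Lambda$ as $(\boldsymbol\xi,\boldsymbol\eta)$, with coordinates $\boldsymbol\xi_v,\boldsymbol\eta_v\in\mathbb F_2^k$. Detect the equations $\eta^{(a)}=\Theta\xi^{(a)}$ by characters indexed by $\boldsymbol\zeta\in(\mathbb F_2^k)^M$, and average over $\Theta$. This gives
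$$\mathbb E\mathcal N_k=2^{-kn}\sum_{\substack{(\boldsymbol\xi,\boldsymbol\eta)\in\Lambda^k\\ \boldsymbol\xi\text{ independent mod }\mathcal T}}\ \ \sum_{\boldsymbol\zeta:\ (\boldsymbol\xi,\boldsymbol\zeta)\text{ flat}}(-1)^{\sum_v\boldsymbol\zeta_v\cdot\boldsymbol\eta_v}.\tag{6.3}$$
Here *flat* means the following. Put $\pi_v=(\boldsymbol\xi_v,\boldsymbol\zeta_v)\in\mathbb F_2^{2k}$, and let $Q(x,x')=x\cdot x'$ be the standard quadratic form on $\mathbb F_2^k\times\mathbb F_2^k$. The pair is flat if
$$Q(\pi_{v_1}+\pi_{v_2}+\pi_{v_3})=0\qquad\text{for all }(v_1,v_2,v_3)\in M_1\times M_2\times M_3.\tag{6.4}$$

For a flat pair, let $D_i$ be the span of the differences $\pi_u-\pi_v$ with $u,v\in M_i$. Taking differences of (6.4) in two of the variables shows that $D_i\perp D_j$ for $i\ne j$, with respect to the polar form of $Q$. So $\dim D_i+\dim D_j\le2k$, and $\sum_i\dim D_i\le3k$.

There are $O_k(1)$ affine subspaces of $\mathbb F_2^{2k}$. So the number of flat pairs with $\sum\dim D_i\le3k-1$ is at most $2^{kn-n/3+o(n)}$. Each $\boldsymbol\xi$ occurs with at most $(\#\Lambda_0)^k=2^{o(n)}$ values of $\boldsymbol\eta$. These pairs therefore contribute $o(1)$ to (6.3).

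Suppose now that $\sum\dim D_i=3k$. Then each $D_i$ has dimension $k$, and $D_i^\perp=D_j$ for all $i\ne j$. So the $D_i$ are all equal to a single space $D=D^\perp$. The sums in (6.4) affinely span a coset of $D$. The function $Q$ is affine on this coset, so it vanishes on all of it.

If $(0,c)\in D$, then adding $(0,c)$ to the argument in (6.4) shows that
$$c\cdot(\boldsymbol\xi_{v_1}+\boldsymbol\xi_{v_2}+\boldsymbol\xi_{v_3})=0$$
for every medium triangle. Thus $\sum_ac_a\xi^{(a)}\in\mathcal T$, and independence gives $c=0$. It follows that $D$ is the graph of a symmetric $k\times k$ matrix $C$.

This has two consequences. First, $\boldsymbol\xi$ is *spread*: for each $i$, the $\boldsymbol\xi_v$ with $v\in M_i$ affinely span $\mathbb F_2^k$. Second,
$$\boldsymbol\zeta_v=C\boldsymbol\xi_v+c_i\quad(v\in M_i),\qquad c_1+c_2+c_3=\operatorname{diag}C,\tag{6.5}$$
for some $c_i\in\mathbb F_2^k$. The last equation expresses the vanishing of $Q$ on the coset.

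Conversely, a spread $\boldsymbol\xi$ is independent modulo $\mathcal T$. For such $\boldsymbol\xi$, the $4^k2^{k(k+1)/2}$ choices of $(C,c_1,c_2,c_3)$ in (6.5) give distinct flat pairs with $\sum\dim D_i=3k$.

We next compute the sign in (6.3). By (a) and (b), for $(\xi,\eta)\in\Lambda$ the number $\mathbf 1_{M_i}\cdot\eta$ is independent of $i$. It therefore equals $\sum_{v\in M}\eta_v$. So (6.5) gives
$$\sum_v\boldsymbol\zeta_v\cdot\boldsymbol\eta_v=\sum_{a<b}C_{ab}\big(\xi^{(a)}\cdot\eta^{(b)}+\xi^{(b)}\cdot\eta^{(a)}\big)+\sum_aC_{aa}\,q(\xi^{(a)},\eta^{(a)})=0.$$

Finally, $\Lambda^k$ has $2^{kn}$ elements, and $\boldsymbol\xi$ fails to be spread for at most $2^{kn-n/3+o(n)}$ of them. Hence $\mathbb E\mathcal N_k\to4^k2^{k(k+1)/2}$, which proves (6.2).

*Step 3: the distribution.* By (6.2), each moment $\mathbb E2^{kr_\Theta}$ is bounded. So every subsequence has a further subsequence along which the law of $r_\Theta$ converges, with all these moments, to a probability distribution $(\mu_r)$. We must show that $\mu_r=\alpha_r$.

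Euler's identity gives
$$\sum_r\alpha_rt^r=\alpha_0\prod_{j\ge0}(1+2^{-j}t),$$
which equals $1$ at $t=1$ and vanishes at $t=-1$. Also,
$$\alpha_r\prod_{j<k}(2^r-2^j)=2^{k(k+1)/2}\alpha_{r-k}\qquad(r\geq k).$$
So $(\alpha_r)$ has the parity (6.1) and the moments (6.2).

Taking $k=r$ in (6.2) gives $\mu_r\ll2^{-r(r-1)/2}\ll\alpha_r$. Therefore $f(t)=\sum_r(\mu_r-\alpha_r)t^r$ is entire, vanishes at $t=-1$ and at $t=1,2,4,\dots$, and satisfies
$$|f(t)|\ll\prod_{j\ge0}(1+2^{-j}|t|).$$
The entire function $f(t)/\prod_{j\ge0}(1-2^{-j}t)$ is uniformly bounded on the circles $|t|=3\cdot2^m$, because
$$\prod_{j\in\mathbb Z}\frac{1+3\cdot2^j}{|1-3\cdot2^j|}<\infty .$$
By the maximum principle and Liouville's theorem, it is constant. It vanishes at $t=-1$, so $f=0$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.1.** Identify pairs with triples. After rescaling $\Omega$, we may assume that $\mathcal F(X)\subset\mathcal A(X)$.

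By (3.3), the box of a typical member of $\mathcal F(X)$ is contained in $\mathcal F(X)$, unless that member lies within $o(X)$ of the boundary of $X\Omega$. There are $o(X^2)$ such members. By Lemma 3.2, the boxes contained in $\mathcal F(X)$ cover all but $O(\varepsilon)X^2+o(X^2)$ of its elements.

On each of these boxes, apply Theorem 4.1 to the indicator function $\Phi$ of the condition $\dim\mathrm{Sel}(\sigma)=r+2$. By (3.1), the errors sum to
$$\exp(O(L^2))X^2w^{-1/200}=o(X^2).$$
For typical $\mathbf A$, property (T3) and Propositions 5.1 and 6.1 give
$$\frac1{\#G}\sum_{\gamma\in G}\Phi(\sigma(\mathbf A)+\gamma)=\alpha_r+o(1).$$
This is uniform in $\mathbf A$, since Proposition 6.1 applies to every sequence of data. The atypical members of the boxes contribute $O(\varepsilon)X^2+o(X^2)$. Hence
$$\#\{(A,B)\in\mathcal F(X):\dim\mathrm{Sel}_2(E_{A,B})=r+2\}=\alpha_r\,\#\mathcal F(X)+O(\varepsilon)X^2+o(X^2).$$
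Since $\#\mathcal F(X)\asymp X^2$, letting $X\to\infty$ and then $\varepsilon\to0$ proves the first assertion.

Coprimality at the primes $p\le y$ is a congruence condition, and only $O(X^2/y)$ pairs have a common prime factor greater than $y$. Letting $y\to\infty$ proves the second assertion.

An isomorphism class has a unique model $y^2=x^3+a_4x+a_6$ with integer coefficients and no prime $p$ such that $p^4\mid a_4$ and $p^6\mid a_6$. Its naive height is $\max(4|a_4|^3,27a_6^2)$. It has full rational 2-torsion exactly when the three roots are integers. The consecutive differences $A,B>0$ of the roots identify these classes with the pairs such that:

- $A\equiv B\pmod 3$;
- the roots are not all divisible by $9$, which is a condition on $(A,B)$ modulo $27$;
- $p^2\nmid\gcd(A,B)$ for every prime $p\ne3$.

The height is homogeneous of degree $6$ in $(A,B)$, and $a_4=-(A^2+AB+B^2)/3$. So a height bound defines a dilate of a fixed bounded Jordan measurable region. The same truncation of the congruence conditions proves the last assertion. ∎

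**Proof of Corollary 1.2.** Put $r=\dim\mathrm{Sel}_2(E)-2$. The rank is at most the $2^\infty$-Selmer corank, which is at most $r$. The corank is congruent to $r$ modulo $2$, by the alternating Cassels–Tate pairing. Now use $\alpha_0>0.2097$, $\alpha_1>0.4194$ and $\alpha_0+\alpha_1>0.6291$. ∎

**Proof of Corollary 1.3.** We first show that the second moment of $\#\mathrm{Sel}_2$ on $\mathcal A(X)$ is bounded.

For odd $p$ with $p^2\nmid A_1A_2A_3$, Lemma 3.1 shows that $W_p$ depends only on $\mathbf A$ modulo $p^2$. Each of its six ramified possibilities has density $1/(2p)+O(p^{-2})$. The event $p^2\mid A_1A_2A_3$ has density $O(p^{-2})$. Leaving the local condition unspecified in that event, we obtain a constant-module family with effectively equidistributed local conditions, in the sense of [KS, Definition 2.6].

If an odd prime $p$ divides $A_1A_2A_3$ exactly once, put
$$\tau_{i,p}=\tfrac12\#\{d\in W_p:d_i=1\}.$$
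Put $\tau_{i,p}=1$ otherwise, and let $\tau_i=\prod_p\tau_{i,p}$. The bound for Selmer moments by Tamagawa ratios [KS, Theorem 2.7 and Remark 2.9] and the sieve bound [KS, Theorem 3.2] give, respectively,
$$\mathbb E(\#\mathrm{Sel}_2)^2\ll1+\sum_{i=1}^3\mathbb E\,\tau_i^2,\qquad \mathbb E\,\tau_i^2\ll\prod_{p\le X}\overline{\tau_{i,p}^2},$$
where the bar denotes the mean over residue classes modulo $p^2$.

By Lemma 3.1, $\tau_{i,p}=2$ with density $1/(2p)+O(p^{-2})$, namely when $p\mid A_i$ and $(A_{i+1}/p)=1$. Also $\tau_{i,p}=1/2$ with density $2/p+O(p^{-2})$, namely when $p\mid A_{i+1}A_{i+2}$. Otherwise $\tau_{i,p}=1$. Hence
$$\overline{\tau_{i,p}^2}=1+\frac3{2p}-\frac34\cdot\frac2p+O(p^{-2})=1+O(p^{-2}),$$
and the second moment is bounded.

Each family in Theorem 1.1 has positive density in some $\mathcal A(CX)$. So $\#\mathrm{Sel}_2$ and $\dim\mathrm{Sel}_2$ are uniformly integrable on it, and their means converge to those of the limiting distribution. By Euler's identity,
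$$\sum_r2^{r+2}\alpha_r=12,\qquad\sum_rr\alpha_r=\sum_{j\ge0}\frac1{2^j+1}.$$
Since the rank is at most $\dim\mathrm{Sel}_2-2$, the corollary follows. ∎
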